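\documentclass[11pt]{article}
\usepackage[a4paper, total={7in, 9in}]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{\bfseries Theorem}
\newtheorem{lem}[thm]{\bfseries Lemma}
\newtheorem{cor}[thm]{\bfseries Corollary}
\newtheorem{defn}[thm]{\bfseries Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\kNN{k\text{-}NN}

\begin{document}

\title{$k$-nearest neighbors, depth-three threshold circuits\\ and pseudorandom functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $k$-nearest neighbor representation computes a Boolean function by a vote of the $k$ closest members of a set of labeled prototypes. Hajnal, Liu and Tur\'an asked for superpolynomial lower bounds in this model. For unrestricted $k$ only a linear bound was known for a function in P. We prove an $n^{3/2-o(1)}$ lower bound for every $k$, and show that the superpolynomial question runs into the natural proofs barrier. Weighted $k$-nearest neighbors have exactly the power of depth-three majority circuits, and under the subexponential Ring-LWE assumption these circuits compute pseudorandom functions. The smallest depth previously obtained from a standard assumption was four, and depth two is impossible. An unweighted vote approximates the same functions to any inverse polynomial error. It computes pseudorandom functions exactly if Goldreich's generator is secure on expanders.
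\end{abstract}

\section{Introduction}

The $k$-nearest neighbor rule classifies a point by the majority label among the $k$ prototypes closest to it. In the weighted rule the votes have weights, which depend on the order of the distances and favor closer prototypes. Hajnal, Liu and Tur\'an~\cite{HLT} studied the number of prototypes needed to compute a Boolean function in this way. They gave an exponential lower bound for $k=1$, and a linear one for arbitrary $k$, with or without weights. They asked for superpolynomial bounds for general $k$, and for an understanding of what $k$ contributes.

We consider how far such lower bounds can be pushed. First we give a polynomial time computable function whose $k$-nearest neighbor complexity is $\Omega(n^{3/2}/\log^7 n)$ for every $k$ (Theorem~\ref{th:lower}). As far as we know, this is the first superlinear bound for a function in P with no restriction on $k$. A larger exponent would also improve the best known bound for depth-two circuits with a symmetric gate over threshold gates. The main tool is a lemma on simplifying many threshold functions at once, which holds near all but a very small fraction of the inputs.

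Next we determine the power of the weighted rule. With polynomially many prototypes and polynomial weights, it computes exactly the functions having depth-three majority circuits of polynomial size (Theorem~\ref{th:circ}).

This leads to a question about circuits. By Razborov and Rudich~\cite{RR}, a class containing sufficiently strong pseudorandom functions admits no natural proof of a superpolynomial lower bound. Krause and Lucks~\cite{KL} showed that depth-four majority circuits contain pseudorandom functions under the decisional Diffie--Hellman assumption, and that depth-two majority circuits contain none. They left depth three open. We show that \emph{depth three suffices} under the Ring-LWE assumption (Theorem~\ref{th:ring}). So, under this assumption, three is exactly the depth at which natural proofs stop working for majority circuits, and they do not work for weighted nearest neighbors.

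For the unweighted rule, the same assumption excludes natural proofs that tolerate an inverse polynomial fraction of errors. All natural proofs are excluded under an assumption on Goldreich's generator (Theorem~\ref{th:gold}).

We do not prove the superpolynomial lower bound asked for in~\cite{HLT}. Theorems~\ref{th:lower} and~\ref{th:circ} are unconditional. The results on pseudorandom functions rest on the two assumptions stated in Section~\ref{sec:prf}.

\section{Related work}

The paper closest to ours is that of DiCicco, Podolskii and Reichman~\cite{DPR}. They prove a $2^{\Omega(n/k)}$ lower bound, which gives nothing for $k\ge n$. They also show that, after substitution of variables, the $k$-nearest neighbor rule can evaluate symmetric functions of majority gates, so that strong lower bounds would solve open problems on circuits. Part \emph{a)} of Theorem~\ref{th:circ} is a variant of their simulation. Anthony~\cite{Anthony} gives counting bounds for almost all functions. Redina~\cite{Redina} studies nearest neighbor and min-plus representations.

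Kane and Williams~\cite{KW} prove $n^{3/2-o(1)}$ gate lower bounds for depth-two threshold circuits. Their exponent is still the best for a function in P, also when the top gate is symmetric; see the account in Tomar~\cite{Tomar}. Chen, Tal and Wang~\cite{CTW} reach $n^{5/2-\epsilon}$ for a function in $\mathrm{E^{NP}}$. Our lower bound follows the restriction and counting scheme of Andreev~\cite{Andreev} and of~\cite{KW}. The bound of~\cite{KW} cannot simply be applied, since $m$ prototypes give rise to about $m^2$ comparisons. The use of the Littlewood--Offord inequality to simplify threshold gates is as in~\cite{KW} and Peres~\cite{Peres}. Allowing some adaptivity in return for a much smaller failure probability is the idea of H\aa stad's multi-switching lemma~\cite{Hastad}.

The depth-four construction of~\cite{KL} evaluates the function of Naor and Reingold~\cite{NR}. Boneh \emph{et al.}~\cite{BIPSW} propose depth-three candidates based on new conjectures. The function in Theorem~\ref{th:ring} is that of Banerjee, Peikert and Rosen~\cite{BPR}, and we reproduce their security argument with the parameters we need. They also note that it has constant-depth threshold circuits, and discuss its evaluation by Chinese remaindering and discrete logarithms. What we add is that for a suitable modulus the output is determined by a single real sum of first-layer gates. A theorem of Goldmann, H\aa stad and Razborov~\cite{GHR} then gives depth three.

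Applebaum and Raykov~\cite{AR} build pseudorandom functions from Goldreich's generator~\cite{Goldreich}. Its use with affine expanders is examined by Oliveira, Santhanam and Tell~\cite{OST}. Theorem~\ref{th:gold} combines this approach with the expanders of Kalev and Ta-Shma~\cite{KT}.

\section{Preliminaries}

Logarithms are to base two, $n$ is assumed to be sufficiently large, and $[A]$ is the truth value of $A$. Prototypes are distinct points of $\R^n$ with labels $\pm1$, and distances are Euclidean.

\begin{defn}
A set of prototypes is a \emph{$k$-nearest neighbor representation} of $f:\{0,1\}^n\to\{0,1\}$ if for every $x\in\{0,1\}^n$ some $k$ prototypes are strictly closer to $x$ than all the others, and $f(x)=1$ iff the sum of their labels is nonnegative. The least number of prototypes in such a representation is $\kNN(f)$.

A \emph{weighted representation} also has integer weights $w_1\ge\dots\ge w_k\ge1$. For every $x$ and $r\le k$, the $r$'th smallest distance must be attained by only one prototype, whose label we call $\lambda_r(x)$. It is required that $f(x)=1$ iff $\sum_{r\le k} w_r\lambda_r(x)\ge0$. The \emph{size} is the number of prototypes plus $w_1$.
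\end{defn}

A \emph{ranking system} is a list of affine functions $L_1,\dots,L_m$ with labels $\pm1$, whose values are pairwise distinct at every point of $\{0,1\}^n$. The \emph{rank} of $L_i$ at $x$ is the position of $L_i(x)$ in the increasing order of these values. Squared distances to prototypes are affine on $\{0,1\}^n$. Hence a representation with $m$ prototypes gives a ranking system of $m$ functions with the same votes, after a small generic change in the constant terms. The converse holds up to a factor of two.

\begin{lem}\label{le:real}
For every ranking system $L_1,\dots,L_m$ there are $2m$ prototypes with the following property. For every $x\in\{0,1\}^n$ and $r\le m$, the $r$'th smallest distance from $x$ is attained only once, by a prototype with the label of the function of rank $r$ at $x$.
\end{lem}

\begin{proof}
Put $y=2x-{\bf 1}$ and write $L_i(x)=c_i+\langle v_i,y\rangle$. For $\sigma=\pm1$ let $u_i^\sigma=v_i+\sigma(c_i-C)e_1$, where $e_1$ is the first unit vector. Then $\langle u_i^\sigma,y\rangle$ equals $L_i(x)-C$ if $y_1=\sigma$, and $L_i(x)-2c_i+C$ otherwise. Give the prototype $\frac12{\bf 1}-\tau u_i^\sigma$ the label of $L_i$. Its squared distance from $x$ is
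\[
n/4+\tau\langle u_i^\sigma,y\rangle+\tau^2\|u_i^\sigma\|^2 .
\]
Choose $C$ large, and then $\tau>0$ small. The $m$ prototypes with $\sigma=y_1$ are then strictly closer to $x$ than the rest, and are strictly ordered like the values $L_i(x)$. In particular, the $2m$ prototypes are distinct.
\end{proof}

This removes the extra variable from a similar statement in~\cite{DPR}. We claim no novelty for the lemma; see also~\cite{Redina}.

We write $THR$ for threshold gates with arbitrary real weights, $MAJ$ for threshold gates with polynomially bounded integer weights, and $SYM$ for symmetric gates. A composition such as $MAJ\circ THR$ is the class of polynomial size circuits with these layers, listed from the top. The class of \emph{depth-three majority circuits} is $TC^0_3=MAJ\circ MAJ\circ MAJ$. We use the following theorem of~\cite{GHR}:
\begin{equation}\label{eq:ghr}
MAJ\circ THR=MAJ\circ MAJ .
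\end{equation}

Two distributions are \emph{$t$-indistinguishable} if no circuit of size at most $t$ has acceptance probabilities on them that differ by more than $1/t$. A distribution on $n$-variable Boolean functions is called \emph{pseudorandom} if its truth table is $2^{n^2}$-indistinguishable from a uniform string of length $2^n$. A \emph{natural property}~\cite{RR} is a sequence of sets $\mathcal P_n$ of $n$-variable functions, which have density at least $2^{-O(n)}$ and can be recognized from the truth table by circuits of size $2^{O(n)}$.

\section{A lower bound for every $k$}\label{sec:lower}

In this section we prove the unconditional lower bound. The hard function is the small-bias generator of Alon \emph{et al.}~\cite{AGHP}. Identify $\{0,1\}^{5n}$ with the field of order $2^{5n}$, using an irreducible polynomial found in deterministic polynomial time~\cite{Shoup}. For field elements $\alpha,\beta$ and $x\in\{0,1\}^n$, read as an integer, let
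\[
F_n(\alpha,\beta,x)=\langle\alpha^x,\beta\rangle \bmod 2 ,
\]
where $0^0=1$. This function has $11n$ variables and is computable in polynomial time.

\begin{thm}\label{th:lower}
For every $k$ it holds that $\kNN(F_n)>n^{3/2}/\log^7n$.
\end{thm}

The plan is to find a small cube of inputs on which only a few prototypes enter or leave the set of the $k$ nearest. For this, we compare all prototypes with two whose ranks are a little below and a little above $k$. The choice of these two depends on the input. We therefore need a statement whose failure probability survives a union bound over all pairs.

Set
\[
d=\lceil\log n\rceil+2,\qquad r=\lceil5\log n\rceil,\qquad \eta=n^{-r},\qquad \theta=\frac{\eta}{6n^2},
\]
\[
h=\lceil r\log(1/\theta)+\log n\rceil,\qquad B=\Big\lfloor\frac{n}{drh}\Big\rfloor,\qquad \varepsilon=\frac{9d}{\sqrt B}.
\]
Thus $h=\Theta(\log^3n)$, $B=\Theta(n/\log^5n)$ and $\varepsilon=\Theta(\log^{7/2}n/\sqrt n)$.

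Fix $drB$ disjoint \emph{groups}, each consisting of $h$ of the variables $x_1,\dots,x_n$. Arrange them into $d$ \emph{blocks}, and divide each block into $r$ \emph{levels} of $B$ groups. A \emph{move} in a block flips a nonempty set of its variables. A point $x$ and one move in each block span a \emph{cube through $x$}, consisting of the $2^d$ points obtained by making any subset of these moves. A cube is an affine image of $\{0,1\}^d$. It is specified by $x$ and the set of all flipped variables, so there are at most $4^n$ cubes.

\begin{lem}\label{le:cube}
Let $\ell_1,\dots,\ell_M$ be affine functions without zeros on $\{0,1\}^n$. For all but an $n^{-4}$ fraction of the points $x$, there is a cube through $x$ on which at most $2d\varepsilon M$ of the functions change sign.
\end{lem}

\begin{proof}
Say that a move taking $x$ to $x'$ \emph{threatens} $\ell$ at $x$ if
\[
|\ell(x)|\le d\,|\ell(x')-\ell(x)|.
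\]
If none of the $d$ moves spanning a cube threatens $\ell$, then $\ell$ has constant sign on the cube. Fix a block, and call $x$ \emph{bad} if every move in this block threatens more than $2\varepsilon M$ of the functions at $x$. It suffices to show that a uniform $x$ is bad with probability at most $2^{1-r}$, since $d\,2^{1-r}\le n^{-4}$.

\medskip\noindent\emph{Digits.}
Let $\ell$ be one of the functions, and let $\rho=\rho(\ell)$ be the least number with $\Pr[|\ell(x)|\le\rho]\ge\eta$. Then $\rho>0$ and
\begin{equation}\label{eq:rho}
\Pr[|\ell(x)|<\rho]<\eta .
\end{equation}
For a group $g$, let $\ell^g$ be the linear part of $\ell$ on $g$, and let $x_g$ be the restriction of $x$ to $g$. The \emph{digit} of a pattern $u\in\{0,1\}^g$ is $\lfloor n\,\ell^g(u)/\rho\rfloor$. The pattern is \emph{rare} for $\ell$ if fewer than $\theta2^h$ patterns have this digit. So the patterns that are not rare have at most $1/\theta$ different digits.

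Let $\pi_g$ be the probability that $x_g$ is rare. We claim that
\begin{equation}\label{eq:rare}
\sum_g\pi_g\le\ln(2/\eta).
\end{equation}
Given the variables outside $g$, the event $|\ell(x)|\le\rho$ confines the digit of $x_g$ to at most $2n+1$ values. Hence the probability that $|\ell(x)|\le\rho$ and $x_g$ is rare is at most $(2n+1)\theta$. There are at most $n$ groups, and they are independent. Therefore
\[
\eta\le\Pr[|\ell(x)|\le\rho]\le n(2n+1)\theta+\prod_g(1-\pi_g)\le\frac\eta2+e^{-\sum_g\pi_g},
\]
which gives (\ref{eq:rare}).

\medskip\noindent\emph{Matchings.}
Let $1\le a\le r$, let $I=(i_1,\dots,i_{a-1})$ be a sequence of indices, and let $g$ be a group on level $a$ of the block. Take the patterns on $g$ that are not rare for any of $\ell_{i_1},\dots,\ell_{i_{a-1}}$, and classify them by their $a-1$ digits. There are at most $\theta^{-r}$ classes. Match the patterns within each class in pairs, leaving at most one unmatched. Rare patterns are also unmatched. We call this the \emph{$I$-matching} on $g$.

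Replacing a pattern by its partner is a move, and it changes $\ell_{i_b}$ by less than $\rho(\ell_{i_b})/n$ for every $b<a$. Let $U_I(x)$ be the number of groups $g$ on level $a$ for which $x_g$ is unmatched. By (\ref{eq:rare}) and the choice of $h$,
\begin{equation}\label{eq:unm}
\E\,U_I\le r\ln(2/\eta)+B\theta^{-r}2^{-h}\le r\ln(2/\eta)+1\le\sqrt B .
\end{equation}

\medskip\noindent\emph{Sequences.}
Let $p_I(x,i)$ be the fraction of the groups $g$ on level $a$ such that either $x_g$ is unmatched in the $I$-matching, or the move to its partner threatens $\ell_i$ at $x$. If $x$ is bad then $\sum_ip_I(x,i)\ge2\varepsilon M$ for every $I$, as $2\varepsilon\le1$. Summing over the last index first, we get for every bad $x$
\begin{equation}\label{eq:seq}
\sum_{i_1,\dots,i_r}\ \prod_{a=1}^r p_{(i_1,\dots,i_{a-1})}(x,i_a)\ \ge\ (2\varepsilon M)^r .
\end{equation}
We show that each of the $M^r$ products has expectation at most $2\varepsilon^r$. Markov's inequality then gives the required bound $2^{1-r}$.

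\medskip\noindent\emph{A single sequence.}
Fix $i_1,\dots,i_r$, and use the $(i_1,\dots,i_{a-1})$-matchings on level $a$. Write $p_a$ for the $a$'th factor of the product, $U_a$ for the number of unmatched groups on level $a$, and $\rho_a$ for $\rho(\ell_{i_a})$.

Condition on the variables outside the block, on the unmatched patterns, and, for each matched group, on the pair containing $x_g$. The remaining randomness consists of independent uniform signs $\sigma_g$, one for each matched group, and
\[
\ell_{i_a}(x)=c_a+\sum_g\sigma_g\delta_{a,g}.
\]
Here the move in $g$ changes $\ell_{i_a}$ by $\pm2\delta_{a,g}$. Let $\ell'_a$ be this expression with the groups on levels $a+1,\dots,r$ omitted. For an omitted group $|\delta_{a,g}|<\rho_a/(2n)$, so $|\ell'_a-\ell_{i_a}(x)|\le\rho_a/2$.

Suppose that $|\ell_{i_a}(x)|\ge\rho_a$, and that the move in a group $g$ on level $a$ threatens $\ell_{i_a}$. Then
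\begin{equation}\label{eq:thr}
\delta_{a,g}\ne0\qquad\text{and}\qquad|\ell'_a|\le\tfrac32|\ell_{i_a}(x)|\le3d\,|\delta_{a,g}| .
\end{equation}
Let $q_a$ be the fraction of the groups on level $a$ that are unmatched or satisfy $0<|\delta_{a,g}|$ and $|\ell'_a|\le3d|\delta_{a,g}|$. By (\ref{eq:rho}) and (\ref{eq:thr}), we have $p_a\le q_a$ for all $a$, outside an event of unconditional probability at most $r\eta$. Note that $q_a$ does not depend on the signs on levels $a+1,\dots,r$.

Now fix also the signs on levels $1,\dots,a-1$. Sort the matched groups on level $a$ with $\delta_{a,g}\ne0$ by decreasing $|\delta_{a,g}|$, and let $g$ be the $t$'th. The Littlewood--Offord inequality of Erd\H os~\cite{Erdos}, applied to the first $t$ signs, shows that $\ell'_a$ lies in a given half-open interval of length $2|\delta_{a,g}|$ with probability at most $\binom{t}{\lfloor t/2\rfloor}2^{-t}\le t^{-1/2}$. Thus $|\ell'_a|\le3d|\delta_{a,g}|$ has probability at most $(3d+1)t^{-1/2}\le4dt^{-1/2}$. Summing over $t\le B$, the expectation of $q_a$ over the signs on level $a$ is at most $U_a/B+8d/\sqrt B$.

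Average over the signs on levels $r,r-1,\dots,1$, in this order, and then remove the conditioning. The variables $U_a$ are fixed by the conditioning. They are independent, because $U_a$ depends only on level $a$. So (\ref{eq:unm}) gives
\[
\E\prod_aq_a\le\prod_a\Big(\frac{\E\,U_a}{B}+\frac{8d}{\sqrt B}\Big)\le\varepsilon^r .
\]
Finally, $\prod_ap_a\le1$ and $r\eta\le n^{-r/2}\le\varepsilon^r$. Hence $\E\prod_ap_a\le2\varepsilon^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $m_0=n^{3/2}/\log^7n$ and $s=\lceil4d\varepsilon m_0\rceil=O(n/\log^{5/2}n)$. Let $\mathcal G$ be the set of functions on $\{0,1\}^d$ of the following form: in a ranking system of at most $4s$ functions, test whether at least $t$ of the $k'$ smallest have label $+1$. Here $t$ and $k'$ are arbitrary, and constant functions are included.

The orderings at all points of $\{0,1\}^d$ are determined by the signs of at most $2^d(4s)^2$ linear forms in at most $4s(d+1)$ coefficients. An arrangement of $H$ hyperplanes in $\R^D$ has at most $(H+1)^D$ open cells. Counting also the labels, $t$, $k'$ and the size of the system, we get
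\[
|\mathcal G|\le(4s+2)^3\,2^{4s}\,\big(2^d(4s)^2+1\big)^{4s(d+1)}=2^{O(s\log^2n)}\le2^n .
\]

We claim that for some $\alpha,\beta$, no restriction of $f=F_n(\alpha,\beta,\cdot)$ to a cube belongs to $\mathcal G$. Choose $\alpha,\beta$ uniformly. For a nonempty $S\subseteq\{0,1\}^n$, the polynomial $\sum_{x\in S}\alpha^x$ has fewer than $2^n$ roots $\alpha$. Unless $\alpha$ is a root, the parity of $\sum_{x\in S}f(x)$ is uniform over the choice of $\beta$. So this parity has bias at most $2^{-4n}$. By Fourier inversion, $f$ takes prescribed values on a given cube with probability at most $2^{-2^d}+2^{-4n}\le2^{1-4n}$. Since $4^n\cdot2^n\cdot2^{1-4n}<1$, the claim follows. Fix such $\alpha,\beta$.

Suppose that $\kNN(F_n)\le m_0$. Then $f$ is the vote of the $k$ smallest functions in a ranking system $L_1,\dots,L_m$ with $m\le m_0$. For every pair $j,j'$, apply Lemma~\ref{le:cube} to the differences $L_i-L_j$ $(i\ne j)$ and $L_i-L_{j'}$ $(i\ne j')$. As $m^2n^{-4}<1$, some point $x$ is good for all pairs simultaneously.

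Let $L_j$ and $L_{j'}$ have ranks $k-s$ and $k+s+1$ at this point $x$. If one of these ranks does not exist, choose the corresponding index arbitrarily; the assertion about it below is then vacuous. Take a cube through $x$ on which at most $s$ of the differences for $j,j'$ change sign.

Throughout this cube $L_j$ has rank at most $k$, and at least $k-2s$ functions stay at or below it. These functions are always among the $k$ smallest. Similarly, $L_{j'}$ always has rank at least $k+1$, and at least $m-k-2s$ functions stay at or above it. These are never among the $k$ smallest. At most $4s$ functions remain, and the others contribute a constant to the vote. So the restriction of $f$ to the cube belongs to $\mathcal G$, a contradiction.
\end{proof}

\section{Nearest neighbors and threshold circuits}

In this section we relate the two voting rules to circuits. The first part shows that a larger exponent in Theorem~\ref{th:lower} would carry over to the number of gates in $SYM\circ THR$ circuits.

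\begin{thm}\label{th:circ}
\begin{itemize}
\item[a)] If $f$ is a symmetric function of $s$ threshold functions, then $\kNN(f)\le8s+2$ for $k=2s+1$.
\item[b)] A sequence of Boolean functions has weighted representations of polynomial size iff it belongs to $TC^0_3$.
\end{itemize}
\end{thm}

\begin{proof}
For part \emph{a)}, let $f=\varphi(g_1+\dots+g_s)$. By scaling, there are affine functions $G_i$ with $G_i(x)<0$ if $g_i(x)=1$, and $G_i(x)>2s+2$ if $g_i(x)=0$. Take two copies of each $G_i$, with opposite labels, and the constants $1,2,\dots,2s+1$. Label the constants so that for $j=0,\dots,s$ the first $2j+1$ labels sum to $+1$ if $\varphi(s-j)=1$, and to $-1$ otherwise. This is possible because consecutive targets differ by $0$ or $\pm2$.

If $t$ of the $g_i$ are true, then the $2s+1$ smallest values are the $2t$ copies belonging to them and the first $2(s-t)+1$ constants. Their labels sum to $2f(x)-1$. A small generic change in the constant terms gives a ranking system of $4s+1$ functions, and Lemma~\ref{le:real} applies.

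For part \emph{b)}, first let $f\in TC^0_3$. By repeating and negating gates and adding constants, we can write $f$ as the majority of an odd number $J$ of functions $f_1,\dots,f_J$, each a symmetric function of $s$ threshold functions, where $J$ and $s$ are polynomial. Take the system of part \emph{a)} for each $f_j$. Add to it one constant, larger than all its values and labeled so that the $4s+2$ labels sum to zero. Shift the $j$'th system up by $jC$, where $C$ is large, and take the union.

For $k_j=(j-1)(4s+2)+2s+1$, the labels of the $k_j$ smallest functions now sum to $2f_j(x)-1$. Put $k=k_J$ and $w_r=|\{j:r\le k_j\}|$. These weights are nonincreasing and at most $J$, and the weighted vote is $\sum_j(2f_j(x)-1)$. Apply Lemma~\ref{le:real} again.

Conversely, consider a weighted representation of polynomial size, with ranking system $L_1,\dots,L_m$ and labels $\mu_1,\dots,\mu_m$. With $w_{k+1}=0$, the weighted vote equals
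\[
\sum_{i=1}^m\sum_{r=1}^k\mu_i\,(w_r-w_{r+1})\,\Big[\sum_{j\ne i}[L_j(x)<L_i(x)]<r\Big].
\]
Hence $f\in MAJ\circ MAJ\circ THR$, which is $TC^0_3$ by (\ref{eq:ghr}).
\end{proof}

\section{Pseudorandom functions}\label{sec:prf}

In this section we construct pseudorandom functions with small representations. Both constructions use the following observation. Let $\ell$ be a linear form with nonnegative integer coefficients whose sum is at most $W$, and let $\varphi$ be any real function on $\{0,\dots,W\}$. Then on $\{0,1\}^n$
\begin{equation}\label{eq:step}
\varphi(\ell(x))=\varphi(0)+\sum_{v=1}^W\big(\varphi(v)-\varphi(v-1)\big)\,[\ell(x)\ge v].
\end{equation}
Call $S(x)=\sum_{j=1}^J\varphi_j(\ell_j(x))$ a \emph{short sum} if the $\ell_j$ are such forms and $J$ and $W$ are polynomial in $n$. By (\ref{eq:step}), a short sum is an affine combination of polynomially many $MAJ$ gates.

If the $\varphi_j$ also have polynomially bounded integer values, then after repeating and negating gates, $S$ is a constant plus the number of true gates. In that case every Boolean function of $S(x)$ is in $SYM\circ MAJ$. By Theorem~\ref{th:circ}~\emph{a)} it has polynomial $k$-nearest neighbor complexity for some $k$.

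For $N$ a power of two, let $R=\Z[X]/(X^N+1)$ and $R_q=R/qR$. Write $\|a\|$ for the largest absolute value of a coefficient of $a\in R$, so that $\|ab\|\le N\|a\|\,\|b\|$. We use the decisional Ring-LWE assumption of Lyubashevsky, Peikert and Regev~\cite{LPR}, with secrets drawn from the error distribution as in~\cite{BPR}, and with subexponential hardness.

\medskip\noindent{\bf Assumption R.}
\emph{There are a constant $0<\delta<1$ and distributions $\chi_N$ on $\{e\in R:\|e\|\le N^{1/\delta}\}$ such that the following holds for all large powers of two $N$. Let $q\le2^{N^\delta}$ be a product of distinct primes congruent to $1$ modulo $2N$, and let $M\le2^{N^\delta}$. Choose independently uniform $a_1,\dots,a_M\in R_q$ and $s,e_1,\dots,e_M$ from $\chi_N$. Then $(a_i,a_is+e_i)_{i\le M}$ is $2^{N^\delta}$-indistinguishable from a uniform element of $R_q^{2M}$.}

\medskip
The usual choice of $\chi_N$ is a truncated discrete Gaussian.

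\begin{thm}\label{th:ring}
Under Assumption R there is, for every large $n$, a pseudorandom distribution on $n$-variable functions $f$ with the following properties.
\begin{itemize}
\item[a)] Every $f$ in its support has a depth-three majority circuit and a weighted representation, both of size $n^{O(1)}$.
\item[b)] For every constant $c>0$, with probability at least $1-2^{-n^2}$ there are $f'$ and $k$ such that $\kNN(f')\le n^{O(1)}$ and $f'$ differs from $f$ on at most an $n^{-c}$ fraction of the inputs. The exponent in the size bound depends on $c$.
\end{itemize}
\end{thm}

\begin{proof}
Let $N$ be a power of two with $n^{3/\delta}\le N<2n^{3/\delta}$. We need $3n^2$ distinct primes of size $n^{O(1)}$ that are congruent to $1$ modulo $2N$. Linnik's theorem~\cite{IK} says that every reduced residue class modulo $Q$ contains a prime of size $Q^{O(1)}$. Take a prime $p_0$ between $3n^2$ and $6n^2$, and apply the theorem to the classes modulo $2Np_0$ that are $1$ modulo $2N$ and $j$ modulo $p_0$, for $j=1,\dots,3n^2$. Let $q$ be the product of the primes obtained. Then $q$ is odd and
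\[
2^{3n^2}\le q\le2^{O(n^2\log n)}\le2^{N^\delta}.
\]

Choose a uniform $a\in R_q$ and independent $s_1,\dots,s_n$ from $\chi_N$. Following~\cite{BPR}, let $g(x)\in\{0,\dots,q-1\}$ be the constant coefficient of
\[
a\prod_{i=1}^ns_i^{x_i}\in R_q,\qquad\text{and put}\qquad f(x)=[g(x)>q/2].
\]

\begin{lem}\label{le:sum}
For all $a,s_1,\dots,s_n$ there is a short sum $S(x)=\sum_{j=1}^J\varphi_j(\ell_j(x))$, with $J=3n^2N$ and all $\varphi_j$ taking values in $[0,1)$, such that $S(x)\equiv g(x)/q\pmod1$ for every $x$.
\end{lem}

\begin{proof}
For a prime $p\mid q$, let $c_p$ be the inverse of $q/p$ modulo $p$. Then $\sum_pc_p\,q/p\equiv1\pmod q$, so
\[
\frac{g(x)}q\equiv\sum_{p\mid q}\frac{c_p\,g(x)}p\pmod1 .
\]
As $p\equiv1\pmod{2N}$, the polynomial $X^N+1$ has $N$ distinct roots $\omega$ in $\F_p$. They satisfy $\sum_\omega\omega^t=0$ for $0<t<N$. So the constant coefficient of any $b\in R_p$ is $N^{-1}\sum_\omega b(\omega)$. It follows that $g(x)/q\equiv\sum_{p,\omega}y_{p,\omega}(x)/p\pmod 1$, where $y_{p,\omega}(x)\in\{0,\dots,p-1\}$ is the residue
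\[
c_pN^{-1}a(\omega)\prod_{i=1}^ns_i(\omega)^{x_i}\ \bmod p .
\]

Fix $p$, $\omega$ and a generator $\gamma$ of $\F_p^*$. If $s_i(\omega)\ne0$, write $s_i(\omega)=\gamma^{u_i}$ with $0\le u_i<p-1$. Otherwise put $u_i=np$. Let $\ell(x)=\sum_iu_ix_i$. The product $\prod_is_i(\omega)^{x_i}$ is $0$ if $\ell(x)\ge np$, and is $\gamma^{\ell(x)}$ otherwise. Thus $y_{p,\omega}(x)/p$ is a function of $\ell(x)$, and the coefficients of $\ell$ sum to at most $n^2p$.
\end{proof}

Since $0\le S(x)<J$, the lemma gives
\[
f(x)=\lfloor2S(x)\rfloor\bmod2=\sum_{t=1}^{2J}(-1)^{t-1}\,[2S(x)\ge t].
\]
By (\ref{eq:step}), each bracket is a threshold gate with arbitrary weights over polynomially many $MAJ$ gates. The brackets are combined with weights $\pm1$. So $f\in MAJ\circ THR\circ MAJ$. Applying (\ref{eq:ghr}) to the top two layers gives $f\in TC^0_3$, and Theorem~\ref{th:circ}~\emph{b)} gives the weighted representation. This proves \emph{a)}.

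To prove pseudorandomness we compare $g$ with a noisy version, as in~\cite{BPR}. Define $A_u\in R_q$ for binary strings $u$ of length at most $n$. For the empty string put $A_u=a$. For $u$ of length $i-1$ put
\[
A_{u0}=A_u,\qquad A_{u1}=A_us_i+e_u,
\]
where the $e_u$ are independent samples from $\chi_N$. Let $\tilde g(x)$ be the constant coefficient of $A_x$, and let $\Delta=(2N^{1+1/\delta})^n=2^{O(n\log n)}$.

\begin{lem}\label{le:noisy}
For every $x\in\{0,1\}^n$, the values $\tilde g(x)$ and $g(x)$ differ by at most $\Delta$ modulo $q$. A circuit of size at most $2^{2n^2}$ distinguishes the table of $\tilde g$ from a uniform table over $\Z_q$ with advantage at most $n2^{-n^3}$.
\end{lem}

\begin{proof}
One step of the recursion turns an error of norm at most $E$ into an error of norm at most $N^{1+1/\delta}E+N^{1/\delta}$. This gives the first claim.

For $0\le i\le n$, let $\mathcal H_i$ be the distribution of $(A_x)_{x\in\{0,1\}^n}$ when the $A_u$ with $u$ of length $i$ are independent and uniform, and the recursion is used from there on. Then $\mathcal H_0$ is the true distribution and $\mathcal H_n$ is uniform. The $2^{i-1}$ pairs $(A_{u0},A_{u1})$ with $u$ of length $i-1$ are Ring-LWE samples with secret $s_i$ in $\mathcal H_{i-1}$, and are uniform in $\mathcal H_i$. Once the later secrets and errors are fixed, the rest of the recursion is computed by a circuit of size $2^nn^{O(1)}$. As $N^\delta\ge n^3$, Assumption R bounds the advantage between $\mathcal H_{i-1}$ and $\mathcal H_i$ by $2^{-n^3}$.
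\end{proof}

Let $\tilde f(x)=[\tilde g(x)>q/2]$. Call $v\in\Z_q$ \emph{marginal} if changing it by at most $\Delta$ modulo $q$ can change $[v>q/2]$. There are at most $4\Delta$ marginal values, and $f=\tilde f$ unless the table of $\tilde g$ contains one. This event can be tested by a circuit of size $2^nn^{O(1)}$. So by Lemma~\ref{le:noisy},
\[
\Pr[f\ne\tilde f]\le2^n\cdot4\Delta/q+n2^{-n^3}.
\]
Rounding a uniform table over $\Z_q$ gives a truth table within statistical distance $2^n/q$ of uniform. Using Lemma~\ref{le:noisy} once more, a circuit of size $2^{n^2}$ distinguishes $f$ from a uniform function with advantage at most
\[
2^n(4\Delta+1)/q+2n2^{-n^3}\le2^{-n^2}.
\]
Thus $f$ is pseudorandom.

For part \emph{b)}, let $T=\lceil16Jn^c\rceil$ and
\[
S'(x)=\frac1T\sum_{j=1}^J\lfloor T\varphi_j(\ell_j(x))\rfloor,\qquad f'(x)=\lfloor2S'(x)\rfloor\bmod2 .
\]
The terms of the short sum $TS'$ have polynomially bounded integer values. So $\kNN(f')\le n^{O(1)}$ for some $k$.

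As $|S-S'|\le J/T$, the inequality $f'(x)\ne f(x)$ implies that $\tilde g(x)$ is within $qJ/T+\Delta$ of $0$ or of $q/2$, modulo $q$. Such values form at most an $n^{-c}/2$ fraction of $\Z_q$. By Hoeffding's inequality, they fill more than an $n^{-c}$ fraction of a uniform table with probability at most $\exp(-2^{n-1}n^{-2c})$. By Lemma~\ref{le:noisy}, the corresponding probability for $\tilde g$ exceeds this by at most $n2^{-n^3}$, and so it is below $2^{-n^2}$.
\end{proof}

To remove the error in part \emph{b)} we use a different assumption. Consider a list of $M$ ordered $D$-tuples, each consisting of distinct elements of a set of size $\Lambda$. The list is \emph{$K$-expanding} if any $t\le K$ of its tuples together contain at least $0.9Dt$ elements. Goldreich's generator~\cite{Goldreich} assigns a uniform bit to each of the $\Lambda$ elements. For each tuple, with bits $z_1,\dots,z_D$, it outputs a fixed predicate of these bits. We use the predicate of Applebaum and Lovett~\cite{AL},
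\[
z_1\oplus\dots\oplus z_{\lfloor D/2\rfloor}\oplus\mathrm{majority}(z_{\lfloor D/2\rfloor+1},\dots,z_D).
\]
The following is a form of the expander-based assumption studied in~\cite{AR}. It is less established than Assumption R.

\medskip\noindent{\bf Assumption G.}
\emph{There is a constant $0<\delta<1$ such that for all large $D$, all $\Lambda\ge D^{1/\delta}$ and all $M\le2^{D^\delta}$, the output of the generator on any $\Lambda^{1-\delta}$-expanding list is $2^{D^\delta}$-indistinguishable from uniform.}

\begin{thm}\label{th:gold}
Under Assumption G there is, for every large $n$, a pseudorandom distribution on $n$-variable functions such that every $f$ in its support satisfies $\kNN(f)\le n^{O(1)}$ for some $k$.
\end{thm}

\begin{proof}
We use the following theorem of Kalev and Ta-Shma~\cite{KT}. Let $q$ be a prime and $15\le b+1\le n\le q$. To a polynomial $H$ over $\F_q$ of degree less than $n$, assign the $q$ points
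\[
\big(y,H(y),H'(y),\dots,H^{(b)}(y)\big)\in\F_q^{b+2},\qquad y\in\F_q .
\]
Then for every $K$, any $t\le K$ polynomials are together assigned at least $At$ points, where
\[
A=q-\frac{n(b+2)}2\,(qK)^{1/(b+2)} .
\]

Choose a constant $b\ge14$ with $b+2\ge2/\delta$, and a prime $q$ between $n^{4/\delta}$ and $2n^{4/\delta}$. Let $D=q$, $\Lambda=q^{b+2}$ and $K=\Lambda^{1-\delta}$. Then $(qK)^{1/(b+2)}\le q^{1-\delta/2}\le q/n^2$, so $A\ge0.9q$.

To $x\in\{0,1\}^n$ assign the tuple of the polynomial $H_x(Y)=\sum_ix_iY^{i-1}$, ordered by $y$. These $2^n$ tuples form a $K$-expanding list. Let $f(x)$ be the output of the generator for the tuple of $x$. Since $D^\delta\ge n^4$, Assumption G implies that $f$ is pseudorandom.

Fix the bits of the generator. Each $H_x^{(j)}(y)$ is congruent modulo $q$ to a linear form $\ell_{y,j}(x)$ with coefficients in $\{0,\dots,q-1\}$, and so with values below $nq$. The single form $\ell_y=\sum_{j=0}^b(nq)^j\ell_{y,j}$ has polynomially bounded coefficients and determines all of them. Therefore the bit $z_y(x)$ read at position $y$ is a function of $\ell_y(x)$.

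Give the bits in the parity part of the predicate weight $1$, and those in the majority part weight $q$. Their weighted sum is a short sum whose terms have values in $\{0,1,q\}$. It determines the number of ones in each part, and hence determines $f(x)$. So $f\in SYM\circ MAJ$, and Theorem~\ref{th:circ}~\emph{a)} applies.
\end{proof}

\begin{cor}\label{co:nat}
Let $(\mathcal P_n)$ be a natural property. For all large $n$ the following hold, with polynomial bounds that do not depend on the property.
\begin{itemize}
\item[a)] Under Assumption R, $\mathcal P_n$ contains a function having a depth-three majority circuit and a weighted representation of polynomial size.
\item[b)] Under Assumption R, for each fixed $c>0$, $\mathcal P_n$ contains a function that agrees, on all but an $n^{-c}$ fraction of the inputs, with a function of polynomial $k$-nearest neighbor complexity for some $k$.
\item[c)] Under Assumption G, $\mathcal P_n$ contains a function of polynomial $k$-nearest neighbor complexity for some $k$.
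\end{itemize}
\end{cor}

\begin{proof}
A pseudorandom function belongs to $\mathcal P_n$ with probability at least $2^{-O(n)}-2^{-n^2}>2^{-n^2}$. Now apply Theorems~\ref{th:ring} and~\ref{th:gold}.
\end{proof}

\section{Remarks and open problems}

The depth in Theorem~\ref{th:ring} is optimal. Every function in $MAJ\circ MAJ$ has inverse polynomial correlation with a combinatorial rectangle~\cite{HMPST}. This can be detected from the spectral norm of its communication matrix, so the class contains no pseudorandom functions; see also~\cite{KL}. The case of $THR\circ THR$, which lies between the two depths, is not decided by our arguments.

The proof of Theorem~\ref{th:lower} is itself natural. The property used is that no restriction to a cube belongs to $\mathcal G$. It holds for almost all functions, and it can be checked by a circuit of size $2^{O(n)}$. Under Assumption G, natural proofs for $k$-nearest neighbors therefore stop at some polynomial bound, whose exponent is at least $3/2$. It would be interesting to determine this exponent. Corollary~\ref{co:nat} does not exclude a superpolynomial bound proved by other means, and finding one for a function in P remains open.

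It would also be interesting to base Theorem~\ref{th:gold} on Assumption R. The obstacle is precision. The sum in Lemma~\ref{le:sum} has to be compared with its thresholds to many bits, while an unweighted vote of polynomial size counts to only $O(\log n)$ bits. A related question is whether plain LWE, or a number-theoretic assumption, gives pseudorandom functions in $TC^0_3$. Our proof relies on the commutativity of $R_q$ and on its splitting into small fields.

Finally, Theorem~\ref{th:lower} does not cover the weighted rule, where the order of all $k$ nearest prototypes matters. We do not know a superlinear lower bound on the number of prototypes for a function in P in that model.

\end{document}
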